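\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exe}[thm]{Example}
\numberwithin{equation}{section}

\title[Potential games with incomplete information]{Potential games with incomplete information \\ -- Axial cycles and non-robustness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $g$ be a finite game whose potential has a unique maximiser. Ui proved in 2001 that this action profile is robust to canonical elaborations, leaving open whether it is robust to incomplete information in the original sense of Kajii and Morris. We show that the answer is negative, already for a symmetric $3\times 3$ game with common payoffs. The obstruction is an axial cycle of almost optimal action profiles. We also find all sizes of games for which the answer is positive: there must be two players, one of whom has two actions. For every other size, a nonempty open set of potentials gives games with no robust equilibrium at all.
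\end{abstract}

\maketitle

\section{Introduction}

Let $g=(g_i)_{i=1}^N$ be a game with $N\ge 2$ players and finite action sets $A_i$, $|A_i|\ge 2$, and put $A=\prod_i A_i$. An \emph{elaboration} of $g$, as defined by Kajii and Morris \cite{KM}, consists of a countable set $\Omega$ of states with a common prior $\mathbb{P}$ of full support, a partition of $\Omega$ for each player, and bounded payoffs $u_i:A\times\Omega\to\mathbb{R}$. The cells of the partitions are called \emph{types}. A type of player $i$ is \emph{standard} if $u_i(\cdot,\omega)=g_i$ for all its states $\omega$. We speak of an \emph{$\varepsilon$-elaboration} if, with probability at least $1-\varepsilon$, all players have standard types.

A distribution $\mu$ on $A$ is \emph{robust} if for every $\delta>0$ there is $\varepsilon>0$ such that each $\varepsilon$-elaboration has an equilibrium whose action distribution is within $\delta$ of $\mu$ in the maximum norm. Here and below, equilibria are Bayesian Nash equilibria, and types may randomise. An action profile is robust if the point mass at it is robust.

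The definition describes an analyst who is almost sure of the payoffs, but knows nothing about what the players believe about each other. A robust prediction is one that such an analyst may safely make. The requirement is demanding, since rare types can determine the behaviour of all the others \cite{CvD, Rub}, and even a strict equilibrium may fail it. Sufficient conditions are given in \cite{KM, MOT, MU, OTe}, and \cite{OTa} contains a characterisation for generic supermodular games with binary actions.

A central result of this theory concerns potential games \cite{MS}. A function $V:A\to\mathbb{R}$ is a \emph{potential} of $g$ if $g_i-V$ does not depend on the action of player $i$, for each $i$. An elaboration is \emph{canonical} if every non-standard type is \emph{committed}, that is, has a strictly dominant action \cite{KM2}. Allowing only these elaborations gives a weaker notion of robustness, for which Ui \cite{Ui} proved the following.

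\begin{thm}[Ui]\label{ui}
If $g$ has a potential with a unique maximiser $o$, then $o$ is robust to canonical elaborations.
\end{thm}

The question whether the restriction to canonical elaborations can be dropped goes back to \cite{KM2, Ui}. It can be dropped under supermodularity \cite{MOT, OTe}. Pram \cite{Pram} showed that the two notions coincide if equilibria of the elaborations are replaced by correlated equilibria of their agent normal form, and the recent work \cite{MU2} also takes this route. Takahashi \cite{Tak} showed that the two notions differ in the set-valued form introduced in \cite{MU}. To our knowledge, the case of a single equilibrium, and in particular that of Theorem \ref{ui}, has remained open. We settle it in the negative.

\begin{thm}\label{example}
Consider the two-player game in which both players have the payoff matrix
\begin{equation}\label{matrix}
V=\begin{pmatrix}100&99&0\\ 99&0&99\\ 0&99&99\end{pmatrix}.
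\end{equation}
For every $\varepsilon>0$ there is a finite $\varepsilon$-elaboration in which each equilibrium selects the top left cell with probability at most $2/3$. This game has no robust action distribution.
\end{thm}

The example does not depend on ties between the payoffs, and its size is minimal. More precisely, we have the following classification.

\begin{thm}\label{sizes}
Fix the number of players and their action sets.

\emph{(i)} If $N=2$ and $\min(|A_1|,|A_2|)=2$, then a unique maximiser of a potential is always robust.

\emph{(ii)} In all other cases there is a nonempty open set of functions $V\in\mathbb{R}^A$, each with a unique maximiser, such that no game with potential $V$ has a robust action distribution.
\end{thm}

Part (i) is an instance of the known supermodular theory, so the new content is (ii).

Part of our construction resembles the method by which Cichomski and Os\c{e}kowski \cite{CO} describe the extreme joint laws of two experts' opinions. They split each atom of a law in a proportion $q:(1-q)$, and consistency of the opinions becomes one linear equation for $q$ on each horizontal and each vertical line. Along an axial path, that is, a path whose steps are alternately horizontal and vertical, these equations can be solved one after another. Around an alternating axial cycle, mass can be shifted without disturbing any of them, which destroys extremality.

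Similar equations arise from equilibrium conditions. Suppose that the players observe noisy real signals and take turns changing their actions as the signals grow. Their indifference conditions are then line equations of the above kind on an axial path. We solve them one after another, and the last equation holds because the action profile returns to $o$. Thus an axial cycle in the payoff table produces a localised departure from $o$, which can slide along the line of signals while all equilibrium conditions remain true. To state the resulting criterion, we need two definitions.

\begin{defi}
Call two action profiles \emph{adjacent} if they differ in exactly one coordinate. A set $\Gamma\subset A$ is a \emph{chordless axial cycle} if the adjacency graph on $\Gamma$ is a cycle of length at least $6$.
\end{defi}

\begin{defi}
A potential $V$ is \emph{dominance-free} if for each player $i$ and each ordered pair of distinct mixed actions $\alpha,\alpha'$ of this player there is $b\in A_{-i}$ with $V(\alpha,b)>V(\alpha',b)$.
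\end{defi}

\begin{thm}\label{cycle}
Let $g$ have a dominance-free potential $V$ with a unique maximiser $o$, and put $\ell=V(o)-V$. Suppose that $o$ lies on a chordless axial cycle $\Gamma$ such that
\begin{equation}\label{gap}
50\,\max_{\Gamma}\ell\ <\ \min_{A\setminus\Gamma}\ell .
\end{equation}
Then for every $\varepsilon>0$ there is a finite $\varepsilon$-elaboration in which each equilibrium selects $o$ with probability at most $2/3$.
\end{thm}

The main difficulty is that \emph{all} equilibria close to $o$ must be excluded. In Section 2 we show that rare types can move a unique equilibrium along a continuous path of approximate equilibria and leave no equilibrium behind. The payoffs of these types depend on the state and on the actions of others, as the definition of \cite{KM} permits. Section 3 constructs the sliding equilibrium from which the path is made. It also supplies the unique equilibrium at which the path starts, in the following form.

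\begin{thm}\label{unique}
Let $g$ have a potential with a unique maximiser $o$. For every $\varepsilon>0$ there is a finite canonical $\varepsilon$-elaboration whose only equilibrium is the one in which $o$ is played in all states. Hence no distribution other than the point mass at $o$ is robust, even to canonical elaborations.
\end{thm}

For supermodular games, this is a counterpart of the selection theorem of Frankel, Morris and Pauzner \cite{FMP}. Like them, we compare a strategy profile with its translate, but we need no order on the actions. Theorems \ref{cycle}, \ref{example} and \ref{sizes} are proved in Section 4.

\section{Bonuses, Feedback}

From now on, $g$ has a potential $V$ with a unique maximiser $o$. We call $\ell=V(o)-V$ the \emph{loss} and write $\ell_{\min}$, $\ell_{\max}$ for its smallest and largest positive values. Functions on $A$ are extended multilinearly. The best replies of a standard type are the actions which minimise its expected loss.

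Let $H_i$ be the space of vectors in $\mathbb{R}^{A_i}$ with sum zero, equipped with the maximum norm. To \emph{centre} a vector is to subtract the mean of its entries from each entry.

Fix a finite information structure, that is, a finite $\Omega$ with a prior and partitions, and let $T$ be the set of the types of all players. Let $\Sigma$ be the polytope of strategy profiles $\sigma=(\sigma_\tau)_{\tau\in T}$, and let $H$ be the product containing one copy of $H_i$ for each type of player $i$. For such a type $\tau$, let $U_\tau(\sigma)\in H_i$ be the centred vector of conditional expected payoffs of its actions, computed with $g_i$ or, equivalently, with $V$.

\begin{defi}
Elements of $H$ are called \emph{bonuses}. For $c\in H$, a profile $\sigma$ is a \emph{$c$-equilibrium} if each $\sigma_\tau$ is supported on the actions which maximise $U_\tau(\sigma)+c_\tau$. A continuous path $(\sigma^s,c^s)_{s\in[0,1]}$ in $\Sigma\times H$ is \emph{admissible} if $\sigma^s$ is a $c^s$-equilibrium for every $s$, and $\sigma^0$ is the only $c^0$-equilibrium.
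\end{defi}

We first let the bonus depend on the play. The argument uses the parametrisation of equilibria due to Kohlberg and Mertens \cite{KoM}. The general plan of removing fixed points by a perturbation, and then realising the perturbation in a finite game, appears in Govindan and Wilson \cite{GW}.

\begin{prop}\label{feedback}
Let $C\subset H$ be open and convex, and let $(\sigma^s,c^s)$ be an admissible path with all $c^s\in C$. There is a continuous map $\Phi:\Sigma\times H\to C$ with the following property: if $\sigma$ is a $c$-equilibrium and $c=\Phi(\sigma,c)$, then $\sigma=\sigma^1$.
\end{prop}

\begin{proof}
Let $W=\Sigma+H$ be the affine hull of $\Sigma$, and let $\pi:W\to\Sigma$ be the Euclidean nearest point map. A profile $\sigma$ is a $c$-equilibrium if and only if $\langle U(\sigma)+c,\sigma'-\sigma\rangle\le0$ for all $\sigma'\in\Sigma$, which means that $\pi(\sigma+U(\sigma)+c)=\sigma$. Define $\kappa:W\to H$ by
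$$\kappa(w)=w-\pi(w)-U(\pi(w)).$$
Then $w\mapsto(\pi(w),\kappa(w))$ is a homeomorphism from $W$ onto the set of pairs $(\sigma,c)$ in which $\sigma$ is a $c$-equilibrium. Its inverse is $(\sigma,c)\mapsto\sigma+U(\sigma)+c$.

The given path thus corresponds to a path $(w^s)$ in the open set $O=\kappa^{-1}(C)$, and $\kappa^{-1}(c^0)=\{w^0\}$. Compactly supported homeomorphisms act transitively on a connected open subset of a Euclidean space. Hence there is a homeomorphism $\Theta$ of $W$, equal to the identity outside a compact set $Q\subset O$, with $\Theta(w^1)=w^0$.

For $\chi_0\in(0,1)$, take a continuous $\chi:W\to[\chi_0,1]$ equal to $\chi_0$ on $Q$ and to $1$ outside $O$, and put
$$\varphi(w)=\kappa(w)+\chi(w)\big(c^0-\kappa(\Theta(w))\big).$$
We check that $\varphi$ takes values in $C$. Outside $O$ we have $\varphi=c^0$. On $O\setminus Q$, the point $\varphi(w)$ is a convex combination of $\kappa(w)\in C$ and $c^0$. Finally, $\kappa(Q)$ is a compact subset of $C$, so $\varphi(Q)\subset C$ if $\chi_0$ is small enough.

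Since $\chi>0$, the equality $\varphi(w)=\kappa(w)$ forces $\Theta(w)=w^0$, that is, $w=w^1$. It remains to set $\Phi(\sigma,c)=\varphi(\sigma+U(\sigma)+c)$.
\end{proof}

The map $\Phi$ will be evaluated by non-standard types. Using players as elements of a circuit is a familiar device in complexity theory, see \cite{DGP}.

\begin{defi}
A \emph{gate} is a type with two distinguished actions, \emph{on} and \emph{off}, and with an \emph{input} $L$. The input is an affine function of the mixed actions of finitely many types, all belonging to one player other than the owner of the gate. The gate \emph{works} at a strategy profile if it uses only these two actions, is surely on when $L>0$, and is surely off when $L<0$.
\end{defi}

\begin{prop}\label{gates}
Let $h$ be a continuous real function of the mixed actions of finitely many given types, let $j$ be a player and let $\rho>0$. There are finitely many new gates, and an affine function $L$ of the mixed actions of types of player $j$, such that $|L-h|\le\rho$ whenever the new gates work.
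\end{prop}

\begin{proof}
Let $\mathcal{A}_j$ consist of those $h$ for which the assertion holds for every $\rho$. This is a uniformly closed linear space. It contains the constants and the action probabilities of the given types of player $j$.

We claim that $f\circ h\in\mathcal{A}_k$ whenever $h\in\mathcal{A}_j$, $k\ne j$ and $f:\mathbb{R}\to\mathbb{R}$ is continuous. Let $L$ approximate $h$ within $\rho<1$, and take a fine grid $\min h-1=s_0<s_1<\dots<s_R=\max h+1$. For $1\le r\le R$, introduce a gate of player $k$ with input $L-s_r$, and let $y_r$ be the probability that it is on. If the gates work and $s_{r-1}<L\le s_r$, then
$$f(s_0)+\sum_{l=1}^R\big(f(s_l)-f(s_{l-1})\big)y_l$$
lies between $f(s_{r-1})$ and $f(s_r)$. The claim follows by uniform continuity.

Taking $f(s)=s$, we see that all the spaces $\mathcal{A}_j$ coincide. Taking $f(s)=s^2$, we see that this common space is an algebra. It separates points, so the Stone--Weierstrass theorem applies.
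\end{proof}

We can now replace bonuses by rare types.

\begin{thm}\label{steer}
If $V$ is dominance-free, then there is a constant $\Lambda$, depending only on $V$, with the following property. Suppose that a finite information structure carries an admissible path with $\|c^s_\tau\|<r_\tau$ for all $s$ and $\tau$, and put
$$\varepsilon=\Lambda\sum_{\tau\in T}\mathbb{P}(\tau)r_\tau .$$
Then there is a finite $\varepsilon$-elaboration in which the action distribution of every equilibrium is within $2\varepsilon$ of that of $\sigma^1$.
\end{thm}

\begin{proof}
For $b\in A_{-i}$, let $v_i(b)\in H_i$ be the centred vector $V(\cdot,b)$. Every nonzero $h\in H_i$ is a positive multiple of a difference of two mixed actions, so $b\mapsto\langle h,v_i(b)\rangle$ takes values of both signs. It follows that the vectors $v_i(b)$ generate $H_i$ as a convex cone. It also follows that the differences $v_i(b')-v_i(b)$, with $b,b'$ differing in one coordinate, span $H_i$.

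For each player $i$ (we omit this index), choose a basis $\zeta_k=v_i(b_k')-v_i(b_k)$ of such differences, and numbers $\beta_b\ge0$ with
\begin{equation}\label{beta}
\sum_b\beta_bv_i(b)=-\frac12\sum_k\big(v_i(b_k)+v_i(b'_k)\big).
\end{equation}
Choose $R$ so that, for each player, the vectors $R\sum_k(y_k-\frac12)\zeta_k$ with $y_k\in[0,1]$ cover the unit ball of $H_i$. Let $C=\{c:\|c_\tau\|<r_\tau\text{ for all }\tau\}$ and take $\Phi$ from Proposition \ref{feedback}.

Fix a large integer $J$. We add states to $\Omega$ in two stages and normalise the total mass at the end, which does not affect equilibria. The original types keep the payoffs of $g$ in all their states, old and new, so they are standard.

\smallskip
1. \emph{Producing the bonus.} For an original type $\tau$ of player $i$, put $m_\tau=Rr_\tau\mathbb{P}(\tau)$ and add the following states to $\tau$.
\begin{itemize}
\item For each $b$ with $\beta_b>0$, one state of mass $m_\tau\beta_b$, in which the opponents have new types committed to $b$.
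\item For each $k$, a family of $J$ states of mass $m_\tau/J$ each. In each of them, the opponent whose action distinguishes $b_k$ from $b_k'$ has a new type, called a \emph{lever}. Its off action is the one in $b_k$, and its on action is the one in $b'_k$. Any other opponents have new types committed to their actions in $b_k$.
\end{itemize}
Let $y_{\tau,k}$ be the average probability of being on among these $J$ levers. If the levers use only their two actions, then by \eqref{beta} the new states add $\mathbb{P}(\tau)c_\tau(y)$ to the unnormalised payoff vector $\mathbb{P}(\tau)U_\tau(\sigma)$, where
$$c_\tau(y)=Rr_\tau\sum_k\Big(y_{\tau,k}-\frac12\Big)\zeta_k .$$
The map $y\mapsto c(y)$ is an affine bijection onto $H$, and the image of the unit cube contains $C$. Hence the equation $c(h(\sigma,y))=\Phi(\sigma,c(y))$ defines a continuous map $h$ with coordinates $h_{\tau,k}\in[0,1]$.

\smallskip
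2. \emph{Operating the levers.} Apply Proposition \ref{gates} to $h_{\tau,k}$, regarded as a function of the mixed actions of the original types and the levers, with $\rho=1/J$ and with the owner of $\tau$ as the chosen player. This gives new gates and an affine function $L_{\tau,k}$. For $1\le l\le J$, make the $l$-th lever of the family $(\tau,k)$ a gate with input $L_{\tau,k}-l/J$. If all gates work, then
\begin{equation}\label{track}
|y_{\tau,k}-h_{\tau,k}(\sigma,y)|\le 2/J .
\end{equation}

We now choose payoffs which make the gates work. Since probabilities add up to one, the input of a gate can be written as $L=\sum_{\tau'\in S}\sum_a\gamma_{\tau',a}\sigma_{\tau'}(a)$, where $S$ is a nonempty set of types of another player. For each $\tau'\in S$, add a state in which the gate meets $\tau'$ and any remaining players have new committed types. In this state, the gate receives $\gamma_{\tau',a}$ if it is on and the owner of $\tau'$ plays $a$. It receives $0$ if it is off, and $-1$ for any other action. In all its other states, including those added for other gates, its payoff is identically $0$.

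Give all the states of this stage equal masses, with sum $1/J$. The expected payoffs of a gate are then proportional to $L$ for on, $0$ for off and $-|S|$ for the other actions. So all gates work in every equilibrium.

\smallskip
3. \emph{Passing to the limit.} The new states have total mass at most $\Lambda'\sum_\tau\mathbb{P}(\tau)r_\tau+1/J$, where $\Lambda'$ depends only on $V$. With $\Lambda=\Lambda'+1$ and $J$ large, they have probability at most $\varepsilon$, and we obtain an $\varepsilon$-elaboration.

For each $J$, pick any equilibrium. Let $\sigma^{(J)}$ be its restriction to the original types, and let $y^{(J)}$ be its vector of averages. Up to a positive factor, the centred payoff vector of an original type $\tau$ is
$$U_\tau(\sigma^{(J)})+c_\tau(y^{(J)})+O(1/J).$$
Thus, for any limit point $(\sigma,y)$ of this sequence, $\sigma$ is a $c(y)$-equilibrium. By \eqref{track} we also have $c(y)=\Phi(\sigma,c(y))$, whence $\sigma=\sigma^1$. The equilibria were chosen arbitrarily, so $\sigma^{(J)}\to\sigma^1$ uniformly in this choice. For large $J$, the action distribution conditioned on the original states is therefore within $\varepsilon$ of that of $\sigma^1$. The new states change it by at most $\varepsilon$.
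\end{proof}

\section{Equilibria with noisy signals}

We shall apply Theorem \ref{steer} to the following information structure $\mathcal{I}_n$. For $n\ge2$, put
$$M=n^2,\qquad K=2n^3,\qquad z_\theta=K+1-\theta .$$
A state is a tuple $(\theta,\eta_1,\dots,\eta_N)$ of independent variables. The variable $\theta\in\{1,\dots,K\}$ has probabilities proportional to $z_\theta$, and each $\eta_i$ is uniform on $\{1,\dots,M\}$. The type of player $i$ is the signal $t_i=\theta+\eta_i$. We call it \emph{low} if $t_i\le M$. Note that
\begin{equation}\label{low}
\mathbb{P}(t_i\le M)\le\frac{2M}{K}=\frac1n .
\end{equation}
The two scales are chosen so that $M\ll K\ll M^2$. The first relation makes most beliefs almost translation invariant. The second gives uniqueness.

\begin{prop}\label{drift}
Let $n$ be sufficiently large. If the low types in $\mathcal{I}_n$ play their actions in $o$, and all other types play best replies for $g$, then all types play their actions in $o$.
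\end{prop}

\begin{proof}
Let $\sigma_i(t)$ be the mixed action of player $i$ at the signal $t$, and put $\sigma_i(t)=o_i$ for all integers $t\le M$. Let $e_i(t)$ be the probability which $\sigma_i(t)$ gives to the actions other than $o_i$. Define
$$\bar\sigma_i(\theta)=\frac1M\sum_{k=1}^M\sigma_i(\theta+k),\qquad \bar e_i(\theta)=\frac1M\sum_{k=1}^Me_i(\theta+k),\qquad D=\sum_{i=1}^N\sum_{\theta=1}^K\bar e_i(\theta).$$
We must show that $D=0$. The expected loss is proportional to $\mathcal{E}(\sigma)=\sum_{\theta=1}^Kz_\theta\,\ell(\bar\sigma(\theta))$.

Consider the shifted profile $\sigma_i'(t)=\sigma_i(t-1)$. We have $\bar\sigma'(\theta)=\bar\sigma(\theta-1)$, $\bar\sigma(0)=o$ and $z_{K+1}=0$, so
\begin{equation}\label{gain}
\mathcal{E}(\sigma)-\mathcal{E}(\sigma')=\sum_{\theta=1}^K\ell(\bar\sigma(\theta))\ \ge\ \ell_{\min}\sum_{\theta=1}^K\max_i\bar e_i(\theta)\ \ge\ \frac{\ell_{\min}}{N}D .
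\end{equation}

Next we bound the same difference from above. The shift does not change the actions of the low types, so $\mathcal{E}(\sigma'_i,\sigma_{-i})\ge\mathcal{E}(\sigma)$ for each $i$. Hence, when $\mathcal{E}(\sigma')-\mathcal{E}(\sigma)$ is expanded multilinearly in the increments $\bar\sigma'_i-\bar\sigma_i$, the terms of first order have a nonnegative sum. For each $\theta$ there are fewer than $2^N$ other terms, and each contains at least two increments. Moreover,
$$\|\bar\sigma'_i(\theta)-\bar\sigma_i(\theta)\|_1=\frac{\|\sigma_i(\theta)-\sigma_i(\theta+M)\|_1}{M}\le\frac2M\min\big\{1,\ e_i(\theta)+e_i(\theta+M)\big\}.$$
It follows that
\begin{equation}\label{second}
\mathcal{E}(\sigma)-\mathcal{E}(\sigma')\ \le\ \frac{2^{N+2}\ell_{\max}}{M^2}\sum_{i=1}^N\sum_{\theta=1}^Kz_\theta\big(e_i(\theta)+e_i(\theta+M)\big).
\end{equation}
Since $z$ decreases and $e_i$ vanishes at the low types, $\sum_\theta z_\theta e_i(\theta)\le\sum_\theta z_\theta e_i(\theta+M)$. Furthermore, $e_i(\theta+M)$ enters $D$ with the coefficient $\min(M,z_\theta)/M\ge z_\theta/K$. So the double sum in \eqref{second} is at most $2KD$. Comparing with \eqref{gain}, we get
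$$\frac{\ell_{\min}}{N}D\ \le\ \frac{2^{N+4}\ell_{\max}}{n}D,$$
which forces $D=0$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
In $\mathcal{I}_n$, commit the low types to their actions in $o$ and let the other types be standard. By \eqref{low}, this is a canonical $(N/n)$-elaboration. The constant profile $o$ is an equilibrium, and for large $n$ it is the only one by Proposition \ref{drift}.
\end{proof}

Dividing the signals by $M$ and letting $n\to\infty$ leads to the following model. Let $\xi_1,\dots,\xi_N$ be independent and uniform on $[0,1]$. Player $i$ with the signal $x\in\mathbb{R}$ believes that the signals are $X_j=x-\xi_i+\xi_j$, $1\le j\le N$. We write $F(u)=\mathbb{P}(\xi_1-\xi_2>u)$, so that $F(u)=(1-u)^2/2$ on $[0,1]$ and $F(u)=0$ for $u\ge1$.

\begin{defi}
A step function $p:\mathbb{R}\to A$ is a \emph{limit equilibrium} if, for all $i$ and $x$, the action $p_i(x)$ minimises $a\mapsto\mathbb{E}\,\ell\big(a,(p_j(X_j))_{j\ne i}\big)$ over $A_i$.
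\end{defi}

Translates of a limit equilibrium are limit equilibria. We shall construct a nonconstant one from a chordless axial cycle $\Gamma$ through $o$.

List the points of $\Gamma$ in cyclic order as $o=a^0,a^1,\dots,a^m=o$. The passage from $a^{k-1}$ to $a^k$ is called \emph{move $k$}, and the player who makes it is denoted by $i_k$. The adjacency graph on $\Gamma$ has no cycles of length three or four. So $\Gamma$ contains neither three points on a line parallel to an axis, nor the four corners of an axis-parallel rectangle. In particular, $i_k\ne i_{k+1}$. For $1\le k<m$, let $\hat a^k$ be the profile obtained from $a^{k-1}$ by making move $k+1$ without move $k$. It completes $a^{k-1},a^k,a^{k+1}$ to a rectangle, so $\hat a^k\notin\Gamma$.

Given thresholds $x_1<\dots<x_m$ with gaps greater than $3/4$, put $x_0=-\infty$, $x_{m+1}=\infty$ and
\begin{equation}\label{pulse}
p(x)=a^k\qquad\text{for }x_k\le x<x_{k+1},\quad 0\le k\le m .
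\end{equation}
Say that move $k$ is \emph{made} if $X_{i_k}\ge x_k$. By convention, move $0$ is always made and move $m+1$ never is. The signals differ by at most $1$, so if a move is made, then so are all the moves at least two places before it. This leaves two possibilities:
\begin{itemize}
\item the moves made are exactly those up to some $k$, and the profile played is $a^k$;
\item the moves made are those up to some $k-1$ together with move $k+1$, and the profile played is $\hat a^k$. We denote this event by $I_k$.
\end{itemize}

\begin{prop}\label{limit}
If \eqref{gap} holds, then there are thresholds with $3/4<x_{k+1}-x_k<1$ for $1\le k<m$ such that \eqref{pulse} is a limit equilibrium.
\end{prop}

\begin{proof}
Rescale the loss so that $\min_{A\setminus\Gamma}\ell=1$, and write $\ell_k=\ell(a^k)<1/50$. For $1\le k<m$, put
$$d_k=\ell(\hat a^k)+\ell_k-\ell_{k-1}-\ell_{k+1}\ \ge\ \tfrac{24}{25}\,\ell(\hat a^k).$$
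Set $d_0=d_m=q_0=q_m=0$, and consider the equations
\begin{equation}\label{lines}
d_kq_k-d_{k-1}q_{k-1}=\ell_k-\ell_{k-1},\qquad 1\le k\le m,
\end{equation}
in the unknowns $q_1,\dots,q_{m-1}$. The first $m-1$ of them give $q_k=\ell_k/d_k$, one after another. The last one then holds because the cycle closes, so that $\ell_m=0$. We have
\begin{equation}\label{small}
0<q_k\le q_k\,\ell(\hat a^k)\le\tfrac1{48},\qquad 1\le k<m .
\end{equation}
Since $F(3/4)=1/32$, we can choose the gaps in $(3/4,1)$ so that $F(x_{k+1}-x_k)=q_k$. Then $\mathbb{P}(I_k)\le q_k$ under the belief of any player with any signal.

Fix a player $i$ and a signal $x$, and let $x_k$, $1\le k\le m$, be a threshold nearest to $x$. The thresholds $x_{k\pm1}$ are at distance more than $3/8$ from $x$, and all further ones at distance more than $1$. So only the moves $k-1$, $k$, $k+1$ are in doubt, and the play can leave $\Gamma$ only on $I_{k-1}\cup I_k$ (where $I_0=I_m=\emptyset$). By \eqref{small}, the expected loss of the prescribed action is at most
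\begin{equation}\label{own}
\tfrac1{50}+\tfrac2{48}<\tfrac1{16}.
\end{equation}

\smallskip
\textbf{Case I:} $i=i_k$. Move $k-1$ fails to be made with probability $F(x-x_{k-1})$, and move $k+1$ is made with probability $F(x_{k+1}-x)$. These two events are disjoint. Switching from the action $a^{k-1}_i$ to $a^k_i$ changes the loss by
\begin{align*}
\ell(\hat a^{k-1})-\ell_{k-2}&=\ell_k-\ell_{k-1}+d_{k-1}&&\text{on the first event},\\
\ell_{k+1}-\ell(\hat a^k)&=\ell_k-\ell_{k-1}-d_k&&\text{on the second event},
\end{align*}
and by $\ell_k-\ell_{k-1}$ otherwise. The expected change is thus
$$\ell_k-\ell_{k-1}+d_{k-1}F(x-x_{k-1})-d_kF(x_{k+1}-x).$$
This expression is nonincreasing in $x$, and it vanishes at $x_k$ by \eqref{lines}. So \eqref{pulse} selects the better of the two actions.

With probability at least $1-2F(3/8)>1/2$, neither event occurs and the opponents play $a^k_{-i}$. Any third action then leads outside $\Gamma$. Its expected loss exceeds $1/2$, so by \eqref{own} it is worse than the prescribed one.

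\smallskip
\textbf{Case II:} $i\ne i_k$. The prescribed action is $a_i^{k-1}=a^k_i$. Replace it by another action, both in $a^{k-1}$ and in $a^k$. Since $\Gamma$ contains no rectangle, at least one of the two new profiles lies outside $\Gamma$. So the deviation has expected loss at least $\min(P_{k-1},P_k)$, where $P_l$ is the probability that exactly the moves up to $l$ are made. By symmetry, we may assume that $x\le x_k$.

If $x\ge x_k-1/2$, then move $k$ is made with probability between $1/8$ and $1/2$. Move $k+1$ is made with probability at most $q_k$, and move $k-1$ fails with probability at most $F(3/8)$. Therefore
$$P_k\ge\tfrac18-\mathbb{P}(I_{k-1})-q_k\ge\tfrac1{12},\qquad P_{k-1}\ge\tfrac12-\mathbb{P}(I_k)-F(\tfrac38)\ge\tfrac1{12},$$
and the deviation is unprofitable by \eqref{own}.

If $x<x_k-1/2$, then $k=1$, because the gaps are smaller than $1$. Only move $1$ is now in doubt, and $P_1\le1/8\le P_0$. The prescribed action has expected loss $\ell_1P_1\le\min(P_0,P_1)$, so it is again optimal.
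\end{proof}

\begin{exe}\label{hexagon}
The nonzero entries of \eqref{matrix} form the chordless axial cycle
$$(1,1),\ (2,1),\ (2,3),\ (3,3),\ (3,2),\ (1,2),\ (1,1).$$
The first player changes rows at $x_1,x_3,x_5$, and the second changes columns at $x_2,x_4,x_6$. In the plane of signals, the points
$$(x_1,x_2),\ (x_3,x_2),\ (x_3,x_4),\ (x_5,x_4),\ (x_5,x_6)$$
form an axial path. Without rescaling the loss, they carry the masses $d_k=100,99,99,99,100$, which are split by the quotients $q_k=1/d_k$. As in \cite{CO}, each of the six horizontal and vertical lines through these points contributes one equation of \eqref{lines}. For instance, at the signal $x_1$ the first player expects column $1$ with probability $99/100$ and column $3$ otherwise, so rows $1$ and $2$ both pay $99$.
\end{exe}

\section{Failure of robustness}

We obtain an admissible path by sliding copies of \eqref{pulse} into $\mathcal{I}_n$ through the low types, one after another.

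\begin{proof}[Proof of Theorem \ref{cycle}]
Take $p$ from Proposition \ref{limit}, translated so that $x_m=0$, and put $\lambda=-x_1$. Since $m\ge6$, we have $\lambda>15/4$. Define $\tilde p$ to be equal to $p$ on $[-\lambda-2,\infty)$, and extend it to the left so that it has period $\lambda+2$ on $(-\infty,0)$. On any interval $[x-1,x+1]$, the function $\tilde p$ agrees with a translate of $p$. Hence it is a limit equilibrium.

For integers $0\le s\le K/2$, define a profile in $\mathcal{I}_n$ by
$$\sigma^s_i(t)=\tilde p_i\Big(\frac{t-s}{M}\Big),$$
and interpolate linearly between consecutive integers $s$. The profile $\sigma^0$ is constant and equal to $o$. The constants implicit below depend only on $V$ and $\Gamma$.

\smallskip
1. \emph{Approximate best replies.} We claim that there is a constant $B>0$ such that, for all real $s\in[0,K/2]$, every action used in $\sigma^s$ by a type $t>M$ is within $B/n$ of being a best reply.

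If $t>K/2+M$, then this type and all the types it can meet play their actions in $o$, so there is nothing to prove. Let $M<t\le K/2+M$. Given $t_i=t$, the variable $\eta_i$ has probabilities proportional to $z_{t-1},\dots,z_{t-M}$. These numbers are at least $K/4$ and differ by less than $M$. So we may replace the conditional law of $\eta_i$ by the uniform one, at a cost of $O(1/n)$ in total variation, and then realise all the noises as $\eta_j=\lceil M\xi_j\rceil$.

An action used by our type has the form $\tilde p_i(x)$, where $x=(t-s')/M$ and $s'\in\{\lfloor s\rfloor,\lceil s\rceil\}$. Each opponent $j$ plays the value of $\tilde p_j$ at a point within $2/M$ of $X_j=x-\xi_i+\xi_j$. The density of $X_j$ is at most $1$ and is supported in $[x-1,x+1]$, while the jumps of $\tilde p$ are at least $3/4$ apart. So the opponent's action differs from $\tilde p_j(X_j)$ with probability $O(1/M)$. The belief of our type is therefore within $O(1/n)$ of a belief against which $\tilde p_i(x)$ is optimal. This proves the claim.

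\smallskip
2. \emph{An admissible path.} Put $\rho_\tau=2\ell_{\max}$ for the low types and $\rho_\tau=B/n$ for the others. Every action used by a type $\tau$ in $\sigma^s$ is within $\rho_\tau$ of being a best reply. Let $c^s_\tau$ be obtained by centring the vector
$$a\ \longmapsto\ \min\Big\{\rho_\tau,\ \max_{a'}U_\tau(\sigma^s)(a')-U_\tau(\sigma^s)(a)\Big\}.$$
Adding this vector to $U_\tau(\sigma^s)$ raises all such actions to the maximum, and no action above it. Thus $\sigma^s$ is a $c^s$-equilibrium. The bonus $c^s$ is continuous in $s$, and $\|c^s_\tau\|\le\rho_\tau$.

Let $c^*_\tau$ be the centred vector $2\ell_{\max}\mathbf{1}_{\{o_i\}}$ for the low types of player $i$, and let $c^*_\tau=0$ for all other types. This bonus makes $o_i$ strictly dominant for the low types. By Proposition \ref{drift}, for large $n$ the profile $\sigma^0$ is the only $c^*$-equilibrium. It is also a $c$-equilibrium for every $c$ on the segment from $c^*$ to $c^0$. Following this segment first, and then $(\sigma^s,c^s)$, we get an admissible path which ends at $\sigma^{K/2}$.

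Apply Theorem \ref{steer} with $r_\tau=2\rho_\tau$. By \eqref{low}, we have $\sum_\tau\mathbb{P}(\tau)r_\tau=O(1/n)$. So we obtain a finite $O(1/n)$-elaboration in which the action distribution of every equilibrium is within $O(1/n)$ of that of $\sigma^{K/2}$.

\smallskip
3. \emph{The endpoint.} Suppose that the rescaled signal $(t_{i_1}-K/2)/M$ belongs to
$$\bigcup_{j\ge0}\Big([-\lambda,-1)-j(\lambda+2)\Big).$$
The rescaled signals differ by less than $1$. So in the corresponding copy of $p$, move $1$ is made and move $m$ is not. By the discussion preceding Proposition \ref{limit}, the profile played under $\sigma^{K/2}$ is not $o$.

The signals in $(M,K/2]$ have total probability $3/4+O(1/n)$. Within one period their probabilities agree up to a factor $1+O(1/n)$, and one period has probability $O(1/n)$. Hence the probability of the above event tends to
$$\frac34\cdot\frac{\lambda-1}{\lambda+2}\ >\ \frac34\cdot\frac{11}{23}\ >\ \frac13 .$$
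Together with Step 2, this gives the assertion for all large $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
On the cycle of Example \ref{hexagon} the loss is at most $1$, and elsewhere it equals $100$, so \eqref{gap} holds. To see that $V$ is dominance-free, suppose that a row vector $h$ has sum zero and $hV\le0$ entrywise. For $w=(99,99,100)^{\top}$, the vector $Vw$ has equal entries, so $hVw=0$. As $w$ is positive, we get $hV=0$. Since $\det V=-199\cdot99^2\ne0$, this gives $h=0$. The matrix is symmetric, so the same holds for the second player. Theorem \ref{cycle} now gives the first assertion, and Theorem \ref{unique} excludes all other candidates for a robust distribution.
\end{proof}

It remains to establish the classification.

\begin{proof}[Proof of Theorem \ref{sizes}, part (i)]
We include the short argument, which is the one used for monotone potentials in \cite{MU, OTe}. Let $A_1=\{0,1\}$, and order $A_2$ so that $V(1,b)-V(0,b)$ is nondecreasing in $b$. Then the gain of either player from raising her action is nondecreasing in the action of the other.

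Fix an $\varepsilon$-elaboration. Consider the pure strategy profiles in which the non-standard types play their highest actions and the standard types of player $i$ play actions $\ge o_i$. By compactness in the product topology, one of them, say $s^+$, minimises the expected loss. Comparing it with the profile in which all standard types follow $o$, we see that $s^+$ fails to select $o$ with probability at most $\varepsilon\ell_{\max}/\ell_{\min}$. Define $s^-$ in the same way, with the orders reversed.

Restrict each type $\tau$ to the interval $[s^-_\tau,s^+_\tau]$. The restricted game has an equilibrium $\sigma$, by the Kakutani--Fan--Glicksberg theorem. The non-standard types are not restricted at all. For a standard type, no action above $s_\tau^+$ is better than $s^+_\tau$ against $s^+$. The same is then true against $\sigma$, which lies below $s^+$. Likewise, no action below $s^-_\tau$ is better than $s^-_\tau$. So $\sigma$ is an equilibrium of the unrestricted game. It selects $o$ whenever both $s^-$ and $s^+$ do, which happens with probability at least $1-2\varepsilon\ell_{\max}/\ell_{\min}$.
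\end{proof}

\begin{proof}[Proof of Theorem \ref{sizes}, part (ii)]
The hypotheses of Theorem \ref{cycle} are open conditions on $V$. For being dominance-free, this follows from the compactness of the unit sphere of $H_i$. We have checked the hypotheses for \eqref{matrix}. They also hold for the function on $\{0,1\}^3$ which equals $0$ at $000$ and $111$, equals $100$ at the profile $(1,0,0)$, and equals $99$ elsewhere. Indeed, the six nonconstant profiles form a chordless axial cycle, and each player strictly prefers $1$ against $00$ and $0$ against $11$.

Now take any size not covered by (i). If $N=2$, choose subsets $A_i'\subset A_i$ with three elements. If $N\ge3$, choose subsets with two elements for the first three players and one element for the others. Let $V'$ be the appropriate example on $A'=\prod_iA'_i$. Take maps $\psi_i:A_i\to A'_i$ which fix $A'_i$ pointwise, write $\psi=(\psi_i)$, and put
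$$V_0(a)=V'(\psi(a))-\#\{i:a_i\notin A'_i\}.$$
Let $g$ have a potential $V$ sufficiently close to $V_0$. Then $V$ has a unique maximiser $o\in A'$, and each $a_i\notin A'_i$ is strictly dominated by $\psi_i(a_i)$. Moreover, Theorem \ref{cycle} applies to the restriction of $g$ to $A'$, with the players who have a single action omitted.

Take an $\varepsilon$-elaboration provided by that theorem and extend it to $A$. Each omitted player gets a single standard type, and all standard types get the payoffs of $g$. A non-standard type of player $i$ gets the payoff $u_i(\psi(a),\omega)-\mathbf{1}_{\{a_i\notin A'_i\}}$. This is an $\varepsilon$-elaboration of $g$. Its equilibria use only actions from $A'$, so they are equilibria of the smaller elaboration and select $o$ with probability at most $2/3$. Thus $o$ is not robust, and by Theorem \ref{unique} neither is any other action distribution.
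\end{proof}

\end{document}
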